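\documentclass[letterpaper,10pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[colorlinks=true]{hyperref}

\swapnumbers
\newtheorem*{theorem*}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Zp}{\ZZ_{(p)}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Ga}{\mathbb{G}_a}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\cF}{\mathscr{F}}
\newcommand{\cO}{\mathscr{O}}
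\newcommand{\cI}{\mathscr{I}}
\newcommand{\cL}{\mathscr{L}}
\newcommand{\cR}{\mathscr{R}}
\newcommand{\sExt}{\mathscr{E}\!\mathit{xt}}
\newcommand{\lto}{\longrightarrow}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Fil}{Fil}

\title{Mac~Lane cohomology, buds, and higher extensions\\ of commutative group schemes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We compute the groups $\Ext^i(G,H)$ of abelian fppf sheaves in every degree $i\geq 2$, where $G$ is a commutative formal group and $H$ a smooth commutative group scheme over an arbitrary $\Zp$-algebra. They are the cohomology groups of explicit three-term complexes, built from Lazard's buds and the exponential map. We deduce the higher extension sheaves of every finite locally free group scheme over any base, the torsion in those of an abelian scheme, and the groups $\Ext^i(G,H)$, $i\geq 3$, for all smooth commutative algebraic groups over an algebraically closed field of positive characteristic. Finally, we show that $\sExt^3(A,\Gm)$ is not a torsion sheaf when $A$ is a nonzero complex abelian variety. This disproves an expectation of Ribeiro and Rosengarten.
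\end{abstract}

\section*{Introduction}

Let $G$ and $H$ be abelian groups of a topos. The group $\Ext^2(G,H)$ classifies strictly commutative Picard stacks with homotopy sheaves $G$ and $H$ \cite[XVIII]{SGA4}, and the groups $\Ext^i(G,H)$ contain the Postnikov invariants of their higher analogs. In the same way, biextensions are classified by $\Ext^1(G\otimes^{L}G',H)$ \cite[VII]{SGA7}, and ring-like stacks by the third Mac~Lane cohomology, as Aldrovandi showed by way of biextensions \cite{Ald}. In each case the cocycles come from the first terms of a resolution modeled on the Eilenberg--Mac~Lane complexes. To use such a classification one must compute the groups, and the case needed in geometry is that of group schemes in the fppf topos. Here the basic problem is to determine $\Ext^i(G,H)$ for $i\geq 2$.

This problem was taken up by Breen. He proved that $\Ext^i(A,\Gm)$ is torsion for $i\geq 2$ if $A$ is an abelian scheme over a regular base \cite{Br69a}, and that higher extensions vanish in a range of degrees which grows with the residue characteristics \cite{Br75}. He also found that $\Ext^2(\alpha_2,\Gm)\neq 0$ \cite{Br69b}, and he carried out a complete calculation for $G=H=\Ga$ in characteristic $p$ \cite{Br78}. Recently Ribeiro and Rosengarten proved that the sheaf $\sExt^2(A,\Gm)$ vanishes over every base, and stated the expectation that $\sExt^i(A,\Gm)$ is torsion for all $i\geq 2$ \cite{RR}. Cartier duality for group stacks rests on these vanishing results \cite{Bro,DN}. We know of no general calculation beyond the vanishing range.

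Our main result is such a calculation. Fix a prime $p$. Let $G$ be a formal group and $H$ a smooth group over a $\Zp$-algebra $R$, with Lie algebras $\fg$ and $\fh$. Let $\Hom_q(G,H)$ be the group of homomorphisms modulo terms of degree $>q$, that is, of homomorphisms between Lazard's $q$-buds. Let $\Ext^1_q(G,H)$ be the group of classes of symmetric $2$-cocycles modulo terms of degree $>q$. If $q$ is a power of $p$, the denominators in the formula
\[
 e_q(\alpha)=\exp_H\bigl(q\,\alpha(\log_G x)\bigr)
\]
cancel in degrees $\leq q$, and it defines a homomorphism $e_q\colon\Hom_R(\fg,\fh)\to\Hom_q(G,H)$.

\begin{theorem*}[Theorem~\ref{thm:formal} and Corollary~\ref{cor:formal}]
Let $n$ be a positive multiple of $p$, and let $q$ be the largest power of $p$ dividing $n$. There is a natural exact sequence
\[
 0\lto\Ext^{2n-1}_R(G,H)\lto\Hom_R(\fg,\fh)\overset{e_q}{\lto}\Hom_q(G,H)\lto\Ext^{2n}_R(G,H)\lto 0,
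\]
and $\Ext^{2n+1}_R(G,H)\simeq\Ext^1_q(G,H)$. All the other groups $\Ext^i_R(G,H)$, $i\geq 2$, vanish.
\end{theorem*}

Thus the higher extensions repeat, according to the $p$-adic valuation of $n$, and they are determined by cocycles in at most two variables. The reason is that the Mac~Lane cohomology of $\ZZ$ acts on all these groups. We show that its generator in degree $2n$ carries the low-degree cohomology of the $q$-bud to the degrees around $2n$, and that the only defect is the map $e_q$.

For $H=\Gm$ the characters of the $q$-bud form a flat affine group scheme $D_q(G)$, and $e_q$ is a homomorphism to it from the vector group $\omega_G$ of invariant differentials. Although the next statement concerns algebraic groups, only their formal completions enter the answer.

\begin{theorem*}[Theorems~\ref{thm:finite} and~\ref{thm:abelian}]
Let the base be any $\Zp$-scheme, and let $n,q$ be as above.
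\begin{enumerate}
\item Let $N$ be a finite locally free group scheme, and $0\to N\to G^0\to G^1\to 0$ a resolution by smooth groups. The sheaves $\sExt^i(N,\Gm)$ for $i=2n-2,\,2n-1,\,2n$ are the cohomology sheaves of
\[
 \omega_{G^1}\lto\omega_{G^0}\oplus D_q(G^1)\lto D_q(G^0).
\]
They vanish for all other $i\geq 2$.
\item Let $A$ be an abelian scheme. The torsion subsheaves of $\sExt^{2n-1}(A,\Gm)$ and $\sExt^{2n}(A,\Gm)$ are the kernel and the cokernel of $e_q\colon\omega_A\to D_q(A)$. There is no torsion in the other degrees $i\geq 3$.
\end{enumerate}
\end{theorem*}

We prove this with any smooth group in place of $\Gm$. One consequence is that $\sExt^i(N,\Gm)$ vanishes for all $i>0$ only if $N$ is \'etale. Over an algebraically closed field the answer can be phrased in terms of the Frobenius $F$ and the Verschiebung $V$.

\begin{theorem*}[Theorem~\ref{thm:field}]
Let $G,H$ be smooth commutative algebraic groups over an algebraically closed field $k$ of characteristic $p$, and let $n$ and $q=p^v$ be as above. There is an exact sequence
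\[
 0\to\Ext^{2n-1}_k(G,H)\to\Hom_k(\fg,\fh)\xrightarrow{\circ\, dV^v}\Hom_k(\fg^{(q)},\fh)\to\Ext^{2n}_k(G,H)\to\Hom_k(G[F^v],H)\to 0,
\]
and $\Ext^{2n+1}_k(G,H)\simeq\Ext^1_k(G[F^v],H)$. All the other groups $\Ext^i_k(G,H)$, $i\geq 3$, vanish.
\end{theorem*}

It remains to ask whether the restriction to torsion subsheaves is necessary for abelian schemes. It is, even in characteristic zero.

\begin{theorem*}[Theorem~\ref{thm:nontorsion}]
Let $A$ be an abelian variety over an algebraically closed field $k$, and let $R$ be the henselization at the origin of the surface $xyz+x^4+y^4+z^4=0$. Then $A^\vee(k)\otimes\QQ$ embeds in $\sExt^3(A,\Gm)(R)\otimes\QQ$.
\end{theorem*}

So the expectation in \cite{RR} fails in the first degree left open there. We do not determine the torsion-free part of $\sExt^i(A,\Gm)$ over singular bases in general.

Our computational input consists of the theorems of B\"okstedt \cite{Bok} and of Franjou, Lannes and Schwartz \cite{FLS}. The Mac~Lane cohomology of $\ZZ$ with coefficients in symmetric powers was studied by Franjou and Pirashvili \cite{FP}, and we claim no novelty for section~\ref{sec:prelim}. The relation between buds and these cohomology groups in low degrees is due to Lazard \cite{Laz55}, and it is used extensively by Schwede \cite{Schw}. The passage from Artinian to complete to general rings in section~\ref{sec:finite} follows a standard pattern, also used in \cite{RR}.

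\subsection*{Organization of the material}

Part~\ref{part:one} treats formal groups. After the preliminaries in section~\ref{sec:prelim}, we introduce buds and the map $e_q$ in section~\ref{sec:buds}, prove the main theorem in section~\ref{sec:main}, and specialize it in section~\ref{sec:special}. Part~\ref{part:two} treats group schemes: finite ones in section~\ref{sec:finite}, abelian schemes in section~\ref{sec:abelian}, and algebraic groups in section~\ref{sec:field}. The classes of infinite order are constructed in section~\ref{sec:nontorsion}.

\subsection*{What to read}

The main argument is contained in sections~\ref{sec:prelim} to~\ref{sec:main}. Sections~\ref{sec:abelian} and~\ref{sec:field} depend on section~\ref{sec:finite}. Section~\ref{sec:nontorsion} only uses section~\ref{sec:resolution} and Lemma~\ref{lem:torsion}.

\subsection*{Notations and conventions}

All groups are commutative, and all sheaves are on the big fppf site. The sheaf $\sExt^i(G,H)$ is the one associated to $R\mapsto\Ext^i_R(G,H)$. A \emph{smooth group} is a smooth group scheme of finite presentation, and $\hat G$ is its completion along the unit section. A \emph{formal group} is a formal Lie group of finite dimension. We write $\fg$ and $\omega=\omega_G$ for the Lie algebra of $G$ and its dual. We use that \'etale and fppf cohomology agree for smooth coefficients \cite[III, 11.7]{Gro}.

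Rings are $\Zp$-algebras. This is no restriction for local questions, since every local ring is a $\Zp$-algebra for some $p$. \emph{Throughout, $n$ denotes a positive multiple of $p$, and $q=p^v$ is the largest power of $p$ dividing $n$.}

Complexes are cohomological, and $\fib=\cone[-1]$. If a complex is complete for a decreasing filtration and all its graded pieces have $H^j=0$, then it has $H^j=0$, by successive approximation. We use this without comment.

\part{}\label{part:one}

\section{Preliminaries}\label{sec:prelim}

\subsection{The resolution}\label{sec:resolution}

By a theorem of Deligne \cite[Lecture IV]{Sch}, an abelian group $G$ of a topos has a functorial resolution $P_\bullet(G)\to G$ whose terms are finite sums of objects $\ZZ[G^r]$. Its differentials are integral combinations of integer matrices, independent of $G$. We may assume that it begins with
\[
 \ZZ[G^3]\oplus\ZZ[G^2]\lto\ZZ[G^2]\lto\ZZ[G],
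\]
the first terms of the iterated bar complex $L^2_\bullet(G)$ used in \cite{Ald}.

Let $\cF$ be the category of functors from finitely generated free abelian groups to abelian groups. Let $I$ be the inclusion functor and $S^d$ the $d$-th symmetric power. Then $P_\bullet$ is a projective resolution of $I$ in $\cF$. For $T\in\cF$ put
\[
 C(T)=\Hom_\cF(P_\bullet,T).
\]
The terms of this complex are finite sums of groups $T(\ZZ^r)$. Its cohomology $\Ext^*_\cF(I,T)$ is the \textbf{Mac~Lane cohomology} of $\ZZ$ with values in $T$ \cite{JP}. The functor $C$ is exact, and it commutes with sums, with products, and with tensoring by an abelian group. We use the following properties.
\begin{enumerate}
\item[(C1)] If $T$ is constant, $C(T)$ is acyclic, because $P_\bullet(0)$ is.
\item[(C2)] If $T_1,T_2$ take finitely generated free values and $T_1(0)=T_2(0)=0$, then $C(T_1\otimes T_2)$ is acyclic, hence contractible. This is Pirashvili's vanishing lemma \cite{Pir}.
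\item[(C3)] If multiplication by $m$ on $L$ acts on $T(L)$ as $m^d$, then $m^d-m$ kills $H^*C(T)$. Indeed, this action lies in the center of $\cF$, and it is $m$ on $I$.
\item[(C4)] A class in $\Ext^j_\cF(I,I)$, once lifted to $P_\bullet$, gives a chain map $C(T)\to C(T)[j]$ natural in $T$.
\end{enumerate}

For an abelian sheaf $G$ put $G_L=\Hom(L,G)$, so that $G_{\ZZ^r}=G^r$. The resolution expresses $\RHom(G,H)$ as a total complex built from the complexes $R\Gamma(G^r,H)$. In particular there is a spectral sequence
\begin{equation}\label{eq:ss}
 E_2^{a,b}=H^aC\bigl(L\mapsto H^b(G_L,H)\bigr)\Longrightarrow\Ext^{a+b}(G,H).
\end{equation}

\subsection{Symmetric powers}

Let $\cF_p$ be the category of functors from finite-dimensional $\FF_p$-vector spaces to $\FF_p$-vector spaces. We quote the following.

\begin{theorem}\label{thm:input}
\begin{enumerate}
\item \textup{(\cite{Bok}; see \cite{FP} for an algebraic proof.)} The group $\Ext^i_\cF(I,I)$ is $\ZZ$ for $i=0$, it is $\ZZ/m$ for $i=2m>0$, and it vanishes for odd $i$.
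\item \textup{(\cite{FLS}; compare \cite{Br78}.)} The group $\Ext^i_{\cF_p}(I,S^d)$ is $\FF_p$ if $d$ is a power of $p$ and $2d$ divides $i\geq 0$, and it vanishes otherwise. If $d$ is a power of $p$, the map $\varphi\colon I\to S^d$, $x\mapsto x^d$, induces a surjection on $\Ext^*_{\cF_p}(I,-)$.
\end{enumerate}
\end{theorem}

Fix a generator $u_n$ of $\Ext^{2n}_\cF(I,I)$, and a chain map representing it as in (C4). Put $C_d=C(S^d)\otimes\Zp$. This is a complex of finitely generated free $\Zp$-modules.

\begin{proposition}\label{prop:sym}
Let $d\geq 2$.
\begin{enumerate}
\item $H^i(C_d)$ is $\ZZ/p$ if $d$ is a power of $p$ and $i>0$ is congruent to $1$ modulo $2d$. It vanishes otherwise.
\item If $d$ is a power of $p$ dividing $n$, then $u_n\colon H^1(C_d)\to H^{2n+1}(C_d)$ is bijective.
\end{enumerate}
\end{proposition}

\begin{proof}
For an $\FF_p$-vector space $W$, the complex $P_\bullet(W)\otimes\FF_p$ computes $\mathrm{Tor}^\ZZ_*(W,\FF_p)$. So $P_\bullet\otimes\FF_p$ is a complex of projectives of $\cF_p$, with homology $I$ in degrees $0$ and $1$. Applying $\Hom_{\cF_p}(-,S^d)$ to it gives $C_d/p$. Writing $E^i_d=\Ext^i_{\cF_p}(I,S^d)$, we obtain for every $d\geq 1$ an exact sequence, compatible with $\varphi$,
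\begin{equation}\label{eq:change}
 E_d^{i-2}\lto E_d^i\lto H^i(C_d/p)\lto E_d^{i-1}\lto E_d^{i+1}.
\end{equation}
If $d$ is not a power of $p$, then $C_d/p$ is acyclic, and hence so is $C_d$. If $d=p^r\geq 2$, the two outer maps vanish for degree reasons. Thus $H^i(C_d/p)$ is $\FF_p$ for $i\equiv 0,1\pmod{2d}$, and zero otherwise. By (C3) with $m=p$, the groups $H^i(C_d)$ are killed by $p$. The universal coefficient theorem now gives the first statement.

Suppose that $d$ divides $n$. Then $E^{2n}_d\to H^{2n}(C_d/p)$ is bijective. By Theorem~\ref{thm:input} and the naturality of~\eqref{eq:change}, the map $\varphi_*\colon H^{2n}(C_1/p)\to H^{2n}(C_d/p)$ is onto. Its source is generated by the reduction of $u_n$, because $H^{2n+1}(C_1)=0$. The image of this reduction is the result of applying $u_n$ to the class $\varphi\in H^0(C_d/p)$. Hence $u_n\colon H^0(C_d/p)\to H^{2n}(C_d/p)$ is bijective. The Bockstein maps from these two groups to $H^1(C_d)$ and $H^{2n+1}(C_d)$ are bijective and commute with $u_n$.
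\end{proof}

It follows that, for any $\Zp$-module $M$, the group $H^i(C_d\otimes M)$ can be nonzero only in these cases:
\begin{equation}\label{eq:table}
\begin{aligned}
 d&=1: && i=0,\ \text{ or }\ i\in\{2n-1,\,2n\}\ \text{ for some $n$ divisible by $p$};\\
 d&=p^r>1: && i\in\{0,1\},\ \text{ or }\ i\in\{2n,\,2n+1\}\ \text{ for some $n$ divisible by $d$}.
\end{aligned}
\end{equation}
In degrees $2n-1$, $2n$, $2n+1$ it is killed by $q$.

\begin{corollary}\label{cor:K}
Let $K_d=\fib(u_n\colon C_d\to C_d[2n])$, with $1\leq d\leq q$. Then $H^j(K_d\otimes M)=0$ for $-1\leq j\leq 2$, with one exception: $H^0(K_1\otimes M)\simeq M$ naturally, and the map from this group to $H^0(C_1\otimes M)=M$ is multiplication by $q$.
\end{corollary}

\begin{proof}
Consider $u_n\colon H^j(C_d)\to H^{j+2n}(C_d)$ for $-2\leq j\leq 3$. If $d>1$ it is bijective by Proposition~\ref{prop:sym}. If $d=1$ and $j\neq 0$, both sides vanish, since $n\pm1$ is prime to $p$. If $d=1$ and $j=0$, it is the surjection $\Zp\to\ZZ/q$. So $H^j(K_d)=0$ for $-1\leq j\leq 3$, except that $H^0(K_1)=q\Zp$. Now apply the universal coefficient theorem.
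\end{proof}

\section{Buds}\label{sec:buds}

Let $G,H$ be formal groups over $R$, and put $M=\Hom_R(\fg,\fh)$. Let $J_L$ be the augmentation ideal of $\cO(G_L)$. Define objects of $\cF$ by
\[
 T_d(L)=H(J_L/J_L^{d+1}),\qquad T=\varprojlim T_d .
\]
Thus $T(L)$ is the group of pointed morphisms $G_L\to H$, and $T_d(L)$ is the group of their truncations in degrees $\leq d$. Put
\[
 X=X(G,H)=C(T),\qquad X_d=C(T_d),\qquad \Fil^dX=\ker(X\to X_{d-1}).
\]
Since $H$ is formally smooth, the maps $X_d\to X_{d-1}$ are onto. The filtration is complete, and its graded pieces are the complexes of $R$-modules
\[
 \gr^d=C\bigl(L\mapsto\Sym^d_R(\omega\otimes L)\otimes_R\fh\bigr).
\]
We have $\gr^1=C_1\otimes M$. Zariski locally, choose a basis of $\omega$. Then $\Sym^d_R(\omega\otimes L)$ is a sum of terms $S^{d_1}(L)\otimes\dots\otimes S^{d_g}(L)\otimes R$. By (C2), only those with a single nonzero $d_j$ contribute to cohomology. So, compatibly with $u_n$,
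\begin{equation}\label{eq:gr}
 \gr^d\simeq C_d\otimes M\qquad\text{locally on }\Spec R.
\end{equation}
In particular the restrictions~\eqref{eq:table} apply to $\gr^d$.

If $H$ is a smooth group, we apply this notation to $\hat H$ and omit the hat.

\begin{lemma}\label{lem:compute}
If $G$ is a formal group and $H$ a smooth group, then $\RHom_R(G,H)\simeq X(G,H)$ naturally.
\end{lemma}

\begin{proof}
The $d$-th infinitesimal neighborhood of the origin in $G_L$ is a split nilpotent thickening of $\Spec R$, so it has the same \'etale site. On that site the kernel of the reduction map for $H$ is filtered by quasi-coherent sheaves. Hence the cohomology of this neighborhood with values in $H$ is $R\Gamma(R,H)\oplus T_d(L)$. Passing to the limit gives $R\Gamma(G_L,H)=R\Gamma(R,H)\oplus T(L)$. The constant summand contributes nothing, by (C1).
\end{proof}

\begin{definition}
Let $U_d=T_d(\ZZ)$, and let $Z_d\subset T_d(\ZZ^2)$ be the group of symmetric $2$-cocycles. The \textbf{Lazard complex} of order $d$ is
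\[
 \tau_{\leq1}X_d=\bigl[\,U_d\overset{\delta}{\lto}Z_d\,\bigr],\qquad \delta f(x,y)=f(x+y)-f(x)-f(y).
\]
Its cohomology groups are denoted $\Hom_d(G,H)$ and $\Ext^1_d(G,H)$.
\end{definition}

For a formal group in characteristic $p$, we write $F^v\colon G\to G^{(q)}$ and $V^v\colon G^{(q)}\to G$ for the iterated Frobenius and Verschiebung. Thus $V^vF^v=[q]$, and $F^v$ is $x\mapsto x^q$ in coordinates.

\begin{lemma}\label{lem:exp}
Suppose that $R$ has no $p$-torsion. For $\alpha\in M$ let $f_\alpha=\exp_H\circ\,\alpha\circ\log_G$, a homomorphism over $R[1/p]$.
\begin{enumerate}
\item An element of $\Hom_d(G,H)$ with linear term $\alpha$ is the truncation of $f_\alpha$.
\item In degrees $\leq q$, the series $f_{q\alpha}$ has coefficients in $R$. It is congruent modulo $p$ to $x\mapsto\alpha\bigl(dV^v(x^q)\bigr)$ in these degrees.
\end{enumerate}
\end{lemma}

\begin{proof}
Over $R[1/p]$ the complexes $\gr^j$, $j\geq2$, are acyclic. So a homomorphism of buds is determined by its linear term, which gives the first statement.

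For the second, work locally and choose coordinates. If $\xi$ is an invariant vector field on $G$ and $h\in\cO(H)$, then $\xi(h\circ f_\alpha)=(\alpha(\xi)h)\circ f_\alpha$. The $\cO(G)$-module spanned by the series $h\circ f_\alpha$ is therefore stable under the partial derivatives. Its elements have constant term in $R$. Hence the coefficient of $x^\beta$ in $f_\alpha$ lies in $\frac1{\beta!}R$. We have $p^{|\beta|}/\beta!\in p\Zp$ for $\beta\neq0$. It follows that $f_\alpha(py)$ has coefficients in $pR$, whenever $y$ is a tuple of series over $R$ without constant term.

Modulo terms of degree $>q$ we can write $[q](x)=py(x)+z(x)$, where $z$ is homogeneous of degree $q$ and lifts $dV^v(x^q)$. Then $f_{q\alpha}=f_\alpha\circ[q]$ equals $f_\alpha(py)+\alpha(z)$ modulo terms of degree $>q$.
\end{proof}

For general $R$, the data $G,H,\alpha$ lift, locally on $\Spec R$, to a ring without $p$-torsion. This is because Lazard's universal ring is polynomial in every dimension \cite{Laz55}. We let
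\[
 e_q(\alpha)\in\Hom_q(G,H)
\]
be the image of the truncation of $f_{q\alpha}$. The proof of Theorem~\ref{thm:formal} constructs $e_q$ without choices, and shows that it is additive and functorial in $R$, $G$ and $H$.

\begin{definition}
We let $\Phi_q(G,H)$ be the complex $\bigl[\,M\overset{e_q}{\lto}U_q\overset{\delta}{\lto}Z_q\,\bigr]$, placed in degrees $-1,0,1$.
\end{definition}

\section{Higher extensions of formal groups}\label{sec:main}

\begin{theorem}\label{thm:formal}
Let $G,H$ be formal groups over $R$. For each $n$ there is a zigzag of quasi-isomorphisms, natural in $R$, $G$ and $H$,
\[
 \Phi_q(G,H)\simeq\bigl(\tau_{\geq 2n-1}\tau_{\leq 2n+1}X(G,H)\bigr)[2n].
\]
Its cohomology is killed by a power of $p$. If $i\geq2$ is not of the form $2n-1$, $2n$ or $2n+1$, then $H^i(X(G,H))=0$.
\end{theorem}

\begin{proof}
The last assertion holds for each $\gr^d$ by~\eqref{eq:table}, and hence for $X$. For a complex $Y$, write $W(Y)=(\tau_{\geq2n-1}\tau_{\leq2n+1}Y)[2n]$.

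\emph{Reduction to the bud.} A power of $p$ exceeding $q$ does not divide $n$, nor $n\pm1$. So by~\eqref{eq:table}, $H^j(\gr^d)=0$ for $d>q$ and $2n-1\leq j\leq2n+2$. The same is then true of $\Fil^{q+1}X$, and $W(X)\to W(X_q)$ is a quasi-isomorphism. Since $X_q$ has a finite filtration, this also gives the assertion about $p$-torsion.

\emph{The action of $u_n$.} Let $K=\fib(u_n\colon X_q\to X_q[2n])$. By the naturality of $u_n$, it has a finite filtration whose graded pieces are the fibers of $u_n$ on $\gr^d$, for $1\leq d\leq q$. Apply~\eqref{eq:gr} and Corollary~\ref{cor:K}. We find that
\[
 H^{-1}(K)=H^1(K)=H^2(K)=0,
\]
and that the projection to the first graded piece gives $H^0(K)\simeq H^0(K_1\otimes M)\simeq M$. The long exact sequence of $K$ therefore breaks into
\begin{equation}\label{eq:main}
 0\lto H^{2n-1}(X_q)\lto M\overset{e}{\lto}H^0(X_q)\overset{u_n}{\lto}H^{2n}(X_q)\lto0
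\end{equation}
and an isomorphism $u_n\colon H^1(X_q)\to H^{2n+1}(X_q)$. Here $e$ is a homomorphism, natural in $R$, $G$ and $H$.

\emph{Identification of $e$.} By Corollary~\ref{cor:K}, the linear term of $e(\alpha)$ is $q\alpha$. If $R$ has no $p$-torsion, then $e(\alpha)$ is the truncation of $f_{q\alpha}$, by Lemma~\ref{lem:exp}. Since $e$ commutes with base change, $e=e_q$ for every $R$.

\emph{The quasi-isomorphism.} The map $u_n$ induces a chain map $\tau_{\leq1}X_q\to W(X_q)$. Let $K'$ be its fiber, a complex in degrees $\geq0$. By the above, its cohomology is concentrated in degree $0$. The fiber of $\tau_{\leq1}X_q\to\tau_{\leq1}(X_q[2n])$ maps to both $K$ and $K'$, and both maps are bijective on $H^0$ by the five lemma. So $H^0(K')\simeq M$. The inclusion of this group in the degree $0$ term of $K'$ consists of the map $e_q$ and a null-homotopy of $u_ne_q$. These data define a natural quasi-isomorphism $\Phi_q\to W(X_q)$.
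\end{proof}

Together with Lemma~\ref{lem:compute}, this gives:

\begin{corollary}\label{cor:formal}
Let $G$ be a formal group and $H$ a smooth group over $R$. Then $\Ext^{2n-1}_R(G,H)$ and $\Ext^{2n}_R(G,H)$ are the kernel and the cokernel of $e_q\colon\Hom_R(\fg,\fh)\to\Hom_q(G,H)$, and $\Ext^{2n+1}_R(G,H)\simeq\Ext^1_q(G,H)$. The other groups $\Ext^i_R(G,H)$, $i\geq2$, vanish.\qed
\end{corollary}

\section{Characteristic $p$ and the multiplicative group}\label{sec:special}

In characteristic $p$ the buds can be replaced by Frobenius kernels.

\begin{proposition}\label{prop:charp}
Let $G$ be a formal group and $H$ a smooth group over an $\FF_p$-algebra $R$. There is a natural exact sequence
\[
 0\lto\Hom_R(\fg^{(q)},\fh)\overset{\iota}{\lto}\Hom_q(G,H)\lto\Hom_R(G[F^v],H)\lto0,
\]
where $\iota(\beta)$ is $x\mapsto\beta(x^q)$. Moreover $e_q(\alpha)=\iota(\alpha\circ dV^v)$, and $\Ext^1_q(G,H)\simeq\Ext^1_R(G[F^v],H)$.
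\end{proposition}

\begin{proof}
The formula for $e_q$ is Lemma~\ref{lem:exp}. Let $X'=X(G^{(q)},H)$. Since $F^v$ is an epimorphism of sheaves, Lemma~\ref{lem:compute} gives
\[
 \RHom_R(G[F^v],H)\simeq\cone(F^{v*}\colon X'\to X).
\]
The map $F^{v*}$ sends $\Fil^jX'$ into $\Fil^{qj}X$. We claim that the cone of $\Fil^2X'\to\Fil^{q+1}X$ has $H^i=0$ for $i\leq2$.

Filter the source by $\Fil^jX'$ and the target by $\Fil^{q(j-1)+1}X$, for $j\geq2$. A power of $p$ exceeding $q$ is a multiple of $q$. So the $j$-th graded piece of the target is quasi-isomorphic to its subcomplex $\gr^{qj}$. By~\eqref{eq:gr}, the $j$-th graded map is locally obtained by tensoring with $M$ the map
\[
 C_j/p\lto C_{qj}/p
\]
which raises the variables to the $q$-th power. If $j$ is not a power of $p$, both complexes are acyclic. Otherwise, both have cohomology $\FF_p$ in degrees $0$ and $1$, and none in degrees $2$ and $3$. In that case their first differentials vanish, because $x^j$ and $x^{qj}$ are additive. The map is injective on cochains, so it is bijective on $H^0$ and $H^1$. The claim follows.

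Thus $\cone(X'\to X)\to\cone(X'_1\to X_q)$ is bijective on $H^0$ and $H^1$. We have $H^0(X'_1)=\Hom_R(\fg^{(q)},\fh)$, and $H^1(X'_1)=H^2(X'_1)=0$ by~\eqref{eq:table}. The map $H^0(X'_1)\to H^0(X_q)$ is $\iota$, which is injective. The long exact sequence of the second cone gives the result.
\end{proof}

Now let $R$ be arbitrary and $H=\Gm$, so that $M=\omega_G$. By varying the $R$-algebra, we regard $\omega_G$, $U_q$ and $Z_q$ as affine group schemes of finite presentation. Let $D_q(G)$ be the kernel of $\delta\colon U_q\to Z_q$, the scheme of \textbf{characters of the $q$-bud}. For a smooth group $G$ we write $D_q(G)=D_q(\hat G)$.

\begin{proposition}\label{prop:Gm}
The map $\delta\colon U_q\to Z_q$ is faithfully flat. Hence $D_q(G)$ is flat, and as a complex of sheaves $\Phi_q(G,\Gm)$ is quasi-isomorphic to $[\,e_q\colon\omega_G\to D_q(G)\,]$, placed in degrees $-1,0$.
\end{proposition}

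\begin{proof}
The group $U_q$ is smooth. The obstruction to lifting a point of $Z_q$ along a square-zero ideal $\mathfrak a$ lies in $H^2$ of a complex with graded pieces $\gr^d\otimes_R\mathfrak a$. This group vanishes by~\eqref{eq:table}, so $Z_q$ is smooth as well. By the fiberwise criterion of flatness, it suffices to show that $\Ext^1_q(G,\Gm)=0$ over every algebraically closed field $k$. In characteristic zero this holds because $H^1(\gr^d)=0$ for all $d$. In characteristic $p$ the group is $\Ext^1_k(G[F^v],\Gm)$. It vanishes because $\sExt^1(N,\Gm)=0$ for finite locally free $N$ \cite[VIII, 3.3.1]{SGA7}, and $H^1(k,N^\vee)=0$.
\end{proof}

By Proposition~\ref{prop:charp}, in characteristic $p$ the group $D_q(G)$ is an extension of the Cartier dual $G[F^v]^\vee$ by the vector group $\omega_{G^{(q)}}$, and $e_q$ takes values in the latter.

\part{}\label{part:two}

\section{Finite group schemes}\label{sec:finite}

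Let $N$ be a finite locally free group scheme and $H$ a smooth group. Choose an exact sequence
\[
 0\lto N\lto G^0\lto G^1\lto0
\]
with $G^0$ and $G^1$ smooth. One always exists \cite[2.2.1]{Beg}. Restriction to the formal completions gives a map
\[
 \rho\colon\RHom_R(N,H)\simeq\cone\bigl(\RHom_R(G^1,H)\to\RHom_R(G^0,H)\bigr)\lto\hat X(R),
\]
where $\hat X(R)=\cone\bigl(X(\hat G^1,H)\to X(\hat G^0,H)\bigr)$. Put
\[
 \Psi_q=\cone\bigl(\Phi_q(\hat G^1,H)\to\Phi_q(\hat G^0,H)\bigr),
\]
a complex in degrees $[-2,1]$. The complexes $X(\hat G^j,H)$ have no cohomology in degrees $2n-2$ and $2n+2$. So Theorem~\ref{thm:formal} gives
\begin{equation}\label{eq:hatX}
 H^{2n+\epsilon}(\hat X(R))\simeq H^\epsilon(\Psi_q)\quad(-2\leq\epsilon\leq1),\qquad H^i(\hat X(R))=0\ \text{ for all other }i\geq2 .
\end{equation}

\begin{proposition}\label{prop:compare}
If $R$ is a strictly henselian local ring, then $\rho$ is bijective on $H^i$ for $i\geq2$.
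\end{proposition}

\begin{proof}
Let $Y(R)=\fib(\rho)$.

\emph{Artinian rings.} If $R$ is Artinian, the identity component $N^\circ$ is infinitesimal and equals $N\cap\hat G^0$. The quotient $\Gamma=N/N^\circ$ is constant. The preimage of $\hat G^1$ in $G^0$ is finite locally free over $\hat G^1$, and $\hat G^0$ is an open and closed part of it. So $0\to N^\circ\to\hat G^0\to\hat G^1\to0$ is exact, and $\rho$ is the restriction to $N^\circ$. Since $R\Gamma(R,H)=H(R)$, we obtain
\begin{equation}\label{eq:artin}
 Y(R)\simeq\RHom_\ZZ(\Gamma,H(R)).
\end{equation}
Its cohomology is in degrees $0$ and $1$.

\emph{Complete rings.} Let $R$ be complete Noetherian, and put $R_j=R/\fm^j$. Each $N_L$ is a finite sum of strictly henselian local schemes. By~\eqref{eq:ss}, $\RHom_R(N,H)$ is therefore $C(L\mapsto H(N_L))$. This complex is the limit of the corresponding complexes over the rings $R_j$, with surjective transition maps because $H$ is smooth. The same is true of $\hat X(R)$. Hence $Y(R)\simeq R\varprojlim Y(R_j)$. The transition maps on $H^1Y(R_j)=\Ext^1_\ZZ(\Gamma,H(R_j))$ are onto. So $H^iY(R)=0$ for $i\geq2$, which proves the statement for $R$.

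\emph{The general case.} For $i\geq2$, the source and the target of $H^i(\rho)$ commute with filtered colimits of rings. For the source this follows from~\eqref{eq:ss} and the corresponding property of \'etale cohomology. For the target it follows from~\eqref{eq:hatX}. We may thus assume that $R$ is a strict henselization of a finitely generated $\Zp$-algebra, so that it is excellent.

By Popescu's theorem \cite{Pop}, the completion $\hat R$ is a filtered colimit of smooth $R$-algebras $R_\lambda$. Each has a point over the residue field, and hence a retraction to $R$. A class over $R$ killed by $\rho$ vanishes over $\hat R$, hence over some $R_\lambda$, hence over $R$. A class in the target over $R$ has a preimage over $\hat R$, hence over some $R_\lambda$, and the retraction carries it to a preimage over $R$.
\end{proof}

\begin{theorem}\label{thm:finite}
Let $N$ be a finite locally free group scheme and $H$ a smooth group over a $\Zp$-scheme. Regarding $\Psi_q$ as a complex of sheaves, we have
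\[
 \sExt^{2n+\epsilon}(N,H)\simeq\mathscr{H}^\epsilon(\Psi_q),\qquad-2\leq\epsilon\leq1,
\]
and $\sExt^i(N,H)=0$ for all other $i\geq2$. For $H=\Gm$ we may replace $\Psi_q$ by the complex
\[
 \omega_{G^1}\lto\omega_{G^0}\oplus D_q(G^1)\lto D_q(G^0),
\]
placed in degrees $-2,-1,0$, whose maps are given by $e_q$ and by pullback along $G^0\to G^1$.
\end{theorem}

\begin{proof}
By Proposition~\ref{prop:compare}, the map of presheaves $H^i(\rho)$ becomes an isomorphism after \'etale sheafification for $i\geq2$. Now sheafify for the fppf topology, and use~\eqref{eq:hatX} and Proposition~\ref{prop:Gm}.
\end{proof}

\begin{corollary}
Let $N$ be a finite locally free group scheme over any scheme. Then $\sExt^i(N,\Gm)=0$ for all $i>0$ if and only if $N$ is \'etale.
\end{corollary}

\begin{proof}
If $N$ is \'etale, it is locally a sum of constant cyclic groups, and $\Gm$ is a divisible sheaf. Otherwise, restrict to a geometric point over which $N$ is not \'etale, say of characteristic $p$. By Theorem~\ref{thm:finite} and Proposition~\ref{prop:charp}, the sheaf $\sExt^{2p}(N,\Gm)$ maps onto the cokernel of $G^1[F]^\vee\to G^0[F]^\vee$. This cokernel is $N[F]^\vee\neq0$.
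\end{proof}

\begin{example}
Over $\FF_p$, resolve $\alpha_p$ by $F\colon\Ga\to\Ga$. Both $dF$ and $e_q$ vanish, so $\sExt^{2n-2}(\alpha_p,\Gm)\simeq\Ga$ for every $n$ divisible by $p$. For $n=p=2$ this accounts for Breen's example \cite{Br69b}.
\end{example}

\section{Abelian schemes}\label{sec:abelian}

\begin{theorem}\label{thm:abelian}
Let $A$ be an abelian scheme or a torus over a $\Zp$-scheme, and $H$ a smooth group. For $i\geq3$, the restriction map $\sExt^i(A,H)\to\sExt^i(\hat A,H)$ is an isomorphism on the torsion subsheaf of the source, and its kernel is uniquely divisible.

In particular, the torsion subsheaves of $\sExt^{2n-1}(A,\Gm)$ and $\sExt^{2n}(A,\Gm)$ are the kernel and the cokernel of $e_q\colon\omega_A\to D_q(A)$, and $\sExt^i(A,\Gm)$ is uniquely divisible for all other $i\geq3$.
\end{theorem}

\begin{proof}
It suffices to prove the first statement for the groups over a strictly henselian ring $R$. Put $B=\RHom_R(A,H)$ and $X=X(\hat A,H)$.

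For a prime $\ell\neq p$, the cone of $\ell$ on $B$ is $\RHom_R(A[\ell],H)$. As $A[\ell]$ is constant, this has cohomology in degrees $0$ and $1$. So $\ell$ is bijective on $H^i(B)$ for $i\geq3$.

Next apply Proposition~\ref{prop:compare} to $A[p^j]$, resolved by $p^j\colon A\to A$, and pass to the colimit over $j$. With $\Theta=\QQ/\Zp$, we get isomorphisms
\[
 H^i(B\otimes^L\Theta)\simeq H^i(X\otimes^L\Theta)\simeq H^{i+1}(X)\qquad(i\geq2).
\]
The second holds because $H^i(X)$ and $H^{i+1}(X)$ are killed by a power of $p$. Now consider the exact sequence
\[
 0\lto H^i(B)\otimes\Theta\lto H^i(B\otimes^L\Theta)\lto H^{i+1}(B)[p^\infty]\lto0 .
\]
The left term is divisible and the middle one has finite exponent, so the left term vanishes. Thus for $i\geq3$ the restriction $H^i(B)[p^\infty]\to H^i(X)$ is bijective. Its extension to $H^i(B)$ is therefore split. The kernel has no $p$-torsion and vanishes after tensoring with $\Theta$, so it is uniquely $p$-divisible.

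The last statement follows from Corollary~\ref{cor:formal} and Proposition~\ref{prop:Gm}.
\end{proof}

In characteristic $p$ the sheaf $\sExt^{2n}(A,\Gm)$ maps onto $A[F^v]^\vee$. So it is nonzero for every nonzero abelian variety, ordinary or not.

Over a regular strictly henselian ring, the uniquely divisible summand of $\Ext^i(A,\Gm)$ is zero. This is the first case of the next lemma, which is due to Breen \cite{Br69a}. We recall the argument, since we also need the second case.

\begin{lemma}\label{lem:torsion}
The groups $\Ext^i_S(G,H)$ are torsion for $i\geq2$ in each of the following cases:
\begin{enumerate}
\item $S$ is regular and Noetherian, $G$ is an abelian scheme, and $H=\Gm$;
\item $S$ is the spectrum of an algebraically closed field, and each of $G,H$ is $\Gm$ or an abelian variety.
\end{enumerate}
\end{lemma}

\begin{proof}
We use~\eqref{eq:ss}. The schemes $G_L$ are regular, so $H^b(G_L,\Gm)$ is torsion for $b\geq2$ \cite[II, 1.4]{Gro}. If $H$ is an abelian variety, then $H^b(G_L,H)$ is torsion for $b\geq1$. Indeed, by Weil's extension theorem $H$ is the direct image of its restriction to the generic point of $G_L$, and higher Galois cohomology is torsion.

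By rigidity, or by the description of the units of a torus, $H^0(G_L,H)$ is the sum of a constant and an additive functor of $L$. The functor $\Pic(G_L)$ vanishes if $G=\Gm$. If $G$ is abelian, then modulo constants it is an extension of a N\'eron--Severi functor by the additive functor $L\otimes G^\vee(S)$. Multiplication by $m$ acts on the N\'eron--Severi functor as $m^2$.

Additive functors have torsion Mac~Lane cohomology in positive degrees, by Theorem~\ref{thm:input}. With (C1) and (C3), this shows that only $E_2^{0,0}$ and $E_2^{0,1}$ survive tensoring with $\QQ$.
\end{proof}

\section{Algebraic groups}\label{sec:field}

\begin{theorem}\label{thm:field}
Let $G,H$ be smooth groups over an algebraically closed field $k$ of characteristic $p$. Then $\Ext^i_k(G,H)\to\Ext^i_k(\hat G,H)$ is bijective for $i\geq3$. Consequently there are exact sequences
\[
 0\to\Ext^{2n-1}_k(G,H)\to\Hom_k(\fg,\fh)\xrightarrow{\circ\, dV^v}\Hom_k(\fg^{(q)},\fh)\to\Ext^{2n}_k(G,H)\to\Hom_k(G[F^v],H)\to0
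\]
and isomorphisms $\Ext^{2n+1}_k(G,H)\simeq\Ext^1_k(G[F^v],H)$, and $\Ext^i_k(G,H)=0$ for all other $i\geq3$.
\end{theorem}

\begin{proof}
The consequences follow from Corollary~\ref{cor:formal} and Proposition~\ref{prop:charp}. For any abelian sheaf $H$, put $Y(G,H)=\RHom_k(G/\hat G,H)$. Call the pair $(G,H)$ \emph{good} if $H^iY(G,H)=0$ for $i\geq3$. It suffices to show that all pairs of smooth groups are good.

Goodness is preserved by extensions in $H$. It is also preserved by extensions of smooth groups in $G$, because formal completion is exact on them. By the structure theory of algebraic groups, we may assume that each of $G,H$ is a finite constant group of prime order, $\Ga$, $\Gm$, or an abelian variety.

\emph{$G$ is finite.} Then $Y(G,H)=\RHom_\ZZ(G(k),H(k))$, which has cohomology in degrees $0$ and $1$.

\emph{$G$ is $\Gm$ or an abelian variety.} Apply~\eqref{eq:artin} to $G[m]$, resolved by $m\colon G\to G$. It shows that the cone of $m$ on $Y(G,H)$ has cohomology in degrees $0$ and $1$, for every $m\geq1$. So $H^iY(G,H)$ is uniquely divisible for $i\geq3$. It also lies in an exact sequence between $\Ext^{i-1}_k(\hat G,H)$ and $\Ext^i_k(G,H)$. The first is torsion by Theorem~\ref{thm:formal}. The second is torsion by Lemma~\ref{lem:torsion}, or because $H$ is killed by a prime. Hence $H^iY(G,H)=0$.

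\emph{$G=\Ga$.} Here $p$ kills $H^*Y(G,H)$, so $H=\ZZ/\ell$ is good for $\ell\neq p$. We treat the other groups $H$ in turn.

For $H=\Ga$ we have
\[
 \RHom_k(\Ga,\Ga)=\bigoplus_{d\geq1}C_d\otimes k,\qquad \RHom_k(\hat{\mathbb{G}}_a,\Ga)=\prod_{d\geq1}C_d\otimes k .
\]
By~\eqref{eq:table}, only finitely many $d$ contribute in each degree $\geq2$. So the cohomologies agree in these degrees, and the pair is good.

For $H=\ZZ/p$ we have $Y(\Ga,H)=\RHom_k(\Ga,H)$. The Frobenius of the target $\Ga$ sends the summand of index $d$ to that of index $pd$. It is thus nilpotent on $\Ext^i_k(\Ga,\Ga)$ for $i\geq2$. The Artin--Schreier sequence then shows that the pair is good.

Now let $H$ be $\Ga$ or $\Gm$. The absolute Frobenius of a scheme acts on its \'etale cohomology with values in $H$ through the Frobenius $F_H$ of $H$. On $\Ga^r$ and on its completion, the absolute Frobenius is the composite of $F$ with an automorphism, since $k$ is perfect. Moreover $F$ is an automorphism of $\Ga/\hat{\mathbb{G}}_a$. Therefore $F_H$ acts invertibly on $Y(\Ga,H)$. Taking kernels gives $Y(\Ga,\alpha_p)=Y(\Ga,\mu_p)=0$. For $H=\Gm$ we have $F_H=p$, so also $Y(\Ga,\Gm)=0$.

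Finally let $H$ be an abelian variety. Then $H[p]$ is a successive extension of copies of $\ZZ/p$, $\mu_p$ and $\alpha_p$, so $(\Ga,H[p])$ is good. The group $H^iY(\Ga,H)$ is killed by $p$, so it is a quotient of $H^iY(\Ga,H[p])$. It therefore vanishes for $i\geq3$.
\end{proof}

\begin{example}
Let $E$ be an elliptic curve over $k$. The theorem gives the following groups. The first line is the case treated in \cite{Br78}.
\begin{center}
\begin{tabular}{l l|c c c}
$G$ & $H$ & $\Ext^{2n-1}$ & $\Ext^{2n}$ & $\Ext^{2n+1}$\\ \hline\hline
$\Ga$ & $\Ga$ & $k$ & $k^{v+1}$ & $k^v$\\
$\Gm$ & $\Ga$ & $0$ & $0$ & $0$\\
$\Gm$ & $\Gm$ & $0$ & $\ZZ/q$ & $0$\\
$E$ ordinary & $\Gm$ & $0$ & $\ZZ/q$ & $0$\\
$E$ supersingular & $\Gm$ & $k$ & $k$ & $0$
\end{tabular}
\end{center}
\end{example}

\section{Classes of infinite order}\label{sec:nontorsion}

In this section $k$ is an algebraically closed field of any characteristic. Let $R$ be the henselization at the origin $o$ of
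\[
 k[x,y,z]/(xyz+x^4+y^4+z^4),
\]
and let $S=\Spec R$. Let $f\colon\tilde S\to S$ be the blow-up of $o$. Its exceptional divisor $E$ is the triangle $xyz=0$ in $\PP^2$.

In the chart $y=xs$, $z=xt$, the equation of $\tilde S$ is $st+x(1+s^4+t^4)=0$, which is nonsingular along $x=0$. By symmetry and properness, $\tilde S$ is regular. So $S$ is a two-dimensional hypersurface with an isolated singularity. It is therefore normal, and $f_*\cO=\cO$. The ideal $\cI$ of $E$ is generated by the maximal ideal $\fm$ of $R$, and $\cI^j/\cI^{j+1}=\cO_E(j)$. Since $E$ is a plane cubic, $H^1(E,\cO_E(j))=0$ for $j\geq1$.

For a $k$-scheme $Z$, the normalization of $E$ gives an exact triangle
\begin{equation}\label{eq:normalization}
 R\Gamma(Z\times E,\Gm)\lto R\Gamma(Z\times\PP^1,\Gm)^{\oplus3}\lto R\Gamma(Z,\Gm)^{\oplus3},
\end{equation}
natural in $Z$. The second map takes the ratio of the two restrictions at each node.

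\begin{lemma}\label{lem:descent}
Let $Z$ be a smooth $k$-scheme of finite type. The square
\[
\begin{array}{ccc}
 R\Gamma(Z\times S,\Gm) & \lto & R\Gamma(Z\times\tilde S,\Gm)\\
 \downarrow & & \downarrow\\
 R\Gamma(Z\times o,\Gm) & \lto & R\Gamma(Z\times E,\Gm)
\end{array}
\]
becomes homotopy cartesian after tensoring with $\QQ$.
\end{lemma}

\begin{proof}
We check this on the \'etale stalks of the direct images on $Z\times S$. Away from $Z\times o$ there is nothing to prove. Let $Y$ be a strict localization of $Z\times S$ at a point of $Z\times o$, and put
\[
 Y_0=Y\times_So,\qquad\tilde Y=Y\times_S\tilde S,\qquad E_Y=Y_0\times E .
\]
Both $Y_0$ and $\tilde Y$ are regular, and $Y_0$ is strictly local. By flat base change, $\cO(\tilde Y)=\cO(Y)$ and $\cO(E_Y)=\cO(Y_0)$. It remains to show that $H^j(\tilde Y,\Gm)\to H^j(E_Y,\Gm)$ is a rational isomorphism for $j\geq1$.

For $j\geq2$ both groups are torsion, by regularity and~\eqref{eq:normalization}. For $j=1$ we show that the map is bijective.

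\emph{Injectivity.} Let $\cL$ be a line bundle on $\tilde Y$ which is trivial on $E_Y$. Then $\cI\cL/\cI^j\cL$ is filtered by sheaves $\cO_{E_Y}(j')$ with $j'\geq1$, so its $H^1$ vanishes. The theorem on formal functions and Nakayama's lemma give $H^1(\tilde Y,\cI\cL)=0$. Hence a trivializing section on $E_Y$ lifts to $\tilde Y$. The zero locus of the lift misses the closed fiber, so it is empty.

\emph{Surjectivity.} By~\eqref{eq:normalization}, $\Pic(E_Y)$ is an extension of the group $\ZZ^3$ of multidegrees by the group $\cO(Y_0)^\times$ of gluing parameters. It is generated by the classes of sections $\sigma\colon Y_0\to E_Y$ which avoid the nodes. Indeed, such sections give all multidegrees. If $t$ is a coordinate on a component, with the nodes at $0$ and $\infty$, then the divisor $(t=a)-(t=1)$ has gluing parameter $a^{\pm1}$.

Let $w$ be the closed point of the image of $\sigma$, and lift a local equation of this image to $h\in\cO_{\tilde Y,w}$. The zero scheme of $h$ is quasi-finite over $Y$ at $w$. As $Y$ is henselian, $D=\Spec(\cO_{\tilde Y,w}/h)$ is an open and closed part of that zero scheme, and it is finite over $Y$. So $D$ is closed in $\tilde Y$. It is a Cartier divisor whose restriction to $E_Y$ is the image of $\sigma$.
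\end{proof}

\begin{theorem}\label{thm:nontorsion}
For every abelian variety $A$ over $k$ there is an injection
\[
 A^\vee(k)\otimes\QQ\lto\sExt^3(A,\Gm)(R)\otimes\QQ .
\]
In particular, if $k=\mathbb{C}$ and $A\neq0$, the sheaf $\sExt^3(A,\Gm)$ is nonzero and is not torsion.
\end{theorem}

\begin{proof}
For a Noetherian $k$-scheme $T$ put $\cR(T)=\RHom_T(A,\Gm)\otimes\QQ$. This complex is built from the complexes $R\Gamma(A^r\times T,\Gm)\otimes\QQ$, as in section~\ref{sec:resolution}. So Lemma~\ref{lem:descent}, applied to all $Z=A^r$, gives an exact sequence
\[
 H^2\cR(\tilde S)\oplus H^2\cR(o)\lto H^2\cR(E)\lto H^3\cR(S).
\]
The left term vanishes by Lemma~\ref{lem:torsion}. In the same way, \eqref{eq:normalization} gives an exact sequence
\[
 H^1\cR(\PP^1)^{\oplus3}\lto H^1\cR(o)^{\oplus3}\lto H^2\cR(E)\lto H^2\cR(\PP^1)^{\oplus3}=0 .
\]
The Barsotti--Weil formula says that $\Ext^1_T(A,\Gm)=A^\vee(T)$ (see \cite{RR}), and every morphism $\PP^1\to A^\vee$ is constant. The first map is therefore the coboundary map of a triangle, with coefficients in $A^\vee(k)\otimes\QQ$. Hence $H^2\cR(E)\simeq A^\vee(k)\otimes\QQ$, and this group embeds in $\Ext^3_R(A,\Gm)\otimes\QQ$.

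It remains to show that the kernel of $\Ext^3_R(A,\Gm)\to\sExt^3(A,\Gm)(R)$ is torsion. As $R$ is strictly henselian, every fppf cover of it is refined by a finite locally free one, say $\pi\colon\Spec R'\to S$, of degree $m$. Computing in the \'etale topology, we have $\Ext^3_{R'}(A,\Gm)=\Ext^3_R(A,\pi_*\Gm)$. The norm $\pi_*\Gm\to\Gm$ then shows that a class which vanishes over $R'$ is killed by $m$.
\end{proof}

\begin{remark}
The class constructed here comes from the loop in the dual graph of $E$. The same loop gives rise to $K_{-2}$ of a normal surface in Weibel's calculation \cite{Wei}, although the proof above does not use $K$-theory. By Theorem~\ref{thm:abelian}, in characteristic zero the sheaves $\sExt^i(A,\Gm)$, $i\geq3$, are uniquely divisible, and by Lemma~\ref{lem:torsion} their nonzero sections can only originate from singular schemes.
\end{remark}

\end{document}
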